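\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\mathop{\mathrm{Av}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\title{Invariant measures of exclusion processes with axial drift:
Bernoulli measures and shocks in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study finite-range exclusion processes on $\Z^d$, $d\ge2$, that are driven along one axis and symmetric in all other directions. We prove that an extremal invariant measure is either a Bernoulli measure or a shock. In the second case it lies stochastically between the Bernoulli measures of densities $\rho<1/2$ and $1-\rho$, and converges to them upstream and downstream, inside every paraboloid around the axis. No spatial homogeneity is assumed. As a consequence, an invariant measure is exchangeable if and only if its density has the same limit at both ends of the axis.
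\end{abstract}

\section{Introduction}

The invariant measures of the translation-invariant exclusion process on $\Z^d$ are known when the jump kernel is symmetric: they are the mixtures of the Bernoulli measures $\nu_\rho$. For a general kernel, the same is true of those invariant measures that are also shift-invariant (\cite{L76,L85}). A drift produces further invariant measures, and their description is a long-standing problem.

In one dimension, Liggett \cite{L76} solved this problem for nearest-neighbor jumps. For kernels with finite mean, Bramson, Liggett and Mountford \cite{BLM} proved that an extremal invariant measure is either Bernoulli or a shock connecting densities $0$ and $1$. Such shocks are constructed in \cite{FLS,BM}. On lattices with finitely many lanes, the alternative between homogeneous measures and shocks was established by Amir, Bahadoran, Busani and Saada \cite{ABBS}. These proofs rely on the fact that a long interval has a boundary of bounded size.

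In higher dimensions the problem was taken up by Bramson and Liggett \cite{BL}. They determined the invariant product measures (see also \cite{Jung} for reversible measures). They also studied $v$-homogeneous measures, which by definition are invariant under all shifts orthogonal to a vector $v$. The structure of the remaining invariant measures is left open in \cite[Section 10]{BL}. To our knowledge it has remained unknown, for any kernel with a drift and any $d\ge2$, whether a general invariant measure has limits at infinity, or even whether an invariant measure with constant density must be exchangeable.

We prove the alternative between Bernoulli measures and shocks in every dimension, for all finite-range kernels whose asymmetry is carried by one axis. This class contains the usual driven lattice gas, that is, the model of \cite{KLS} at infinite temperature, whose shocks were simulated in \cite{ACJL}. The shocks satisfy the Rankine--Hugoniot and entropy conditions, and both questions above receive a positive answer. We do not classify the shocks themselves. In particular, we do not decide whether they are $v$-homogeneous, or whether their limiting densities must be $0$ and $1$, which are the first two questions of \cite[Section 10]{BL}. Kernels that are asymmetric in several directions are not covered.

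The argument is organized around the scaling $(t,x_1,x_\perp)\sim(R^2,R^2,R)$, under which the density formally solves
\[
\partial_t u+\partial_1[u(1-u)]=\Delta_\perp u .
\]
Entropy inequalities are obtained by coupling with Bernoulli measures. This method is due to Rezakhanlou \cite{Rez}, and was applied to stationary states of open systems in \cite{Bah}. It only gives information on spatial averages, whereas we need information at a fixed site. The main new tool is a regularity theorem: if an invariant measure is dominated by $\nu_c$ at most sites of a box, then it is dominated by $\nu_{c+\delta}$ at \emph{all} sites of a smaller box. We prove this by an iteration of De Giorgi type (\cite{DG}; see \cite{Sil} for conservation laws), carried out on the particle system until no discrepancy is left. The gain at each step comes from the interaction functional of Varadhan and Bony (see \cite{GP}), which we apply to two families of discrepancies with different speeds. A second use of this functional excludes density oscillations. It is a lattice form of the compensated compactness argument of \cite{Tar}; see \cite{FT} for particle systems with added viscosity.

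The model and results are presented in Section \ref{sec_results}. In Section \ref{sec_structure} we prove the structure theorem (Theorem \ref{th_structure}). That proof uses the regularity theorem (Theorem \ref{th_reg}), which is established in Section \ref{sec_reg}. Entropy estimates needed in both sections are proved in Appendix \ref{app}.

\section{The framework and results}\label{sec_results}

\textbf{Notation.} Let $d\ge2$. We write $x=(x_1,x_\perp)\in\R\times\R^{d-1}$, $|\cdot|$ for the maximum norm, and $e_1=(1,0,\ldots,0)$. For real $R>0$ we set
\[
\Lambda_R=\{x\in\Z^d:\ |x_1|\le R^2,\ |x_\perp|\le R\},\qquad x^R=(x_1/R^2,\,x_\perp/R).
\]
The average over a finite set $B$ is denoted by $\Av_{x\in B}$, and $\langle F,G\rangle=\sum_xF(x)G(x)$. Configurations are elements of $\{0,1\}^{\Z^d}$. Shifts are defined by $\tau_x\eta=\eta(x+\cdot)$, and $\tau_x\mu$ is the image of a measure $\mu$. We write $\mu\le\mu'$ if some coupling $(\eta,\eta')$ of these measures satisfies $\eta\le\eta'$. The Bernoulli product measure of density $c$ is $\nu_c$, with $\nu_c=\nu_1$ for $c>1$ and $\nu_c=\nu_0$ for $c<0$. The letter $C$ denotes constants that may change from line to line.

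\medskip\noindent
\textbf{The model.} Let $p:\Z^d\setminus\{0\}\to[0,\infty)$ have finite support. The exclusion process has generator
\[
LF(\eta)=\sum_{x,z}p(z)\,\eta(x)[1-\eta(x+z)]\,[F(\eta^{x,x+z})-F(\eta)],
\]
where $\eta^{x,y}$ is obtained by exchanging the values at $x$ and $y$. We assume:
\begin{itemize}
\item[(A1)] $\sum_{n\ge1}[p^{*n}(x)+p^{*n}(-x)]>0$ for every $x\neq0$;
\item[(A2)] $p(z)=p(-z)$ whenever $z_\perp\ne0$;
\item[(A3)] $\sum_z z_1p(z)=1$.
\end{itemize}
After a change of lattice basis and of time unit, (A2)--(A3) cover every kernel with nonzero mean such that $p(z)-p(-z)$ is supported on a line. The microscopic and macroscopic currents are
\[
j(\eta,x)=\sum_{z:\,z_\perp=0}z_1p(z)\,\eta(x)[1-\eta(x+z)],\qquad f(c)=\nu_c(j(\cdot,0))=c(1-c).
\]
Let $\mathcal I$ be the set of invariant probability measures, and $\mathcal I_e$ the set of its extremal elements. The map
\begin{equation}\label{symmetry}
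\eta\mapsto 1-\eta(-\,\cdot)
\end{equation}
preserves the dynamics, reverses the order, and sends $\nu_c$ to $\nu_{1-c}$.

Several copies of the process are always run with the same Poisson clocks. This is the basic coupling. It preserves order, and we denote its generator by $\tilde L$. We use two classical facts (\cite{L76}, \cite[Chapter VIII, Section 3]{L85}):
\begin{itemize}
\item[(F1)] The shift-invariant elements of $\mathcal I$ are the mixtures of the $\nu_c$, that is, the exchangeable measures.
\item[(F2)] A shift-invariant invariant measure for two coupled copies $(\eta,\xi)$ is supported on $\{\eta\le\xi\}\cup\{\xi\le\eta\}$.
\end{itemize}

\subsection{Structure of invariant measures}

\begin{theorem}\label{th_structure}
Let $\mu\in\mathcal I_e$. Then either $\mu=\nu_\rho$ for some $\rho\in[0,1]$, or there exists $\rho\in[0,1/2)$ such that:

(i) $\nu_\rho\le\mu\le\nu_{1-\rho}$;

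(ii) for every $\alpha>0$, in the sense of weak convergence,
\[
\lim_{|x|\to\infty,\ x_1\le-\alpha|x_\perp|^2}\tau_x\mu=\nu_\rho,\qquad
\lim_{|x|\to\infty,\ x_1\ge\alpha|x_\perp|^2}\tau_x\mu=\nu_{1-\rho}.
\]
\end{theorem}

\begin{corollary}\label{cor}
For every $\mu\in\mathcal I$, the limits $\mu_\pm=\lim_{n\to\pm\infty}\tau_{ne_1}\mu$ exist and are exchangeable. They satisfy $\mu_-(\eta(0))\le\mu_+(\eta(0))$, with equality if and only if $\mu$ is exchangeable. In particular, $\mu$ is exchangeable in each of the following cases:

(a) $\mu(\eta(x))$ is constant along one line parallel to $e_1$;

(b) $\tau_{ne_1}\mu=\mu$ for some $n\ne0$;

(c) $\mu\le\nu_{1/2}$ or $\mu\ge\nu_{1/2}$.
\end{corollary}

\noindent\textbf{Remark.} It is shown in \cite{BL} that extremal $v$-homogeneous invariant measures are Bernoulli when $v$ is orthogonal to the drift. That hypothesis involves $d-1$ independent shifts, whereas (b) involves one and (a) none.

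\medskip\noindent
\emph{Example.} Let $d=2$ and $p(e_1)>p(-e_1)>0$, and let the other jumps be $\pm(k,1)$ for some $k\in\Z$. The product measure with odds $[p(e_1)/p(-e_1)]^{x_1-kx_2}$ at site $x$ is reversible, and it is extremal by \cite{Jung}. It is a shock with $\rho=0$. For $k\ne0$, it shows that the limits in (ii) cannot be uniform in $x_\perp$.

\subsection{From average to sitewise domination}

Given $\mu$, a finite set $B$ and $n\ge0$, let
\[
U_c(B,n)=\max\Prob\Big(\sum_{B}(\eta-\zeta)^+\le n\Big),\qquad
V_c(B,n)=\max\Prob\Big(\sum_{B}(\zeta-\eta)^+\le n\Big).
\]
The maxima are over all couplings $(\eta,\zeta)$ of $\mu$ and $\nu_c$, and are attained by compactness. Note that $U_c$ is nondecreasing and $V_c$ nonincreasing in $c$.

\begin{theorem}\label{th_reg}
For every $\delta\in(0,1)$ there exists $\eps>0$, depending only on $\delta$ and $p$, such that for all $\mu\in\mathcal I$, $c\in[0,1]$, $R\ge1$ and $x\in\Z^d$,
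\begin{align*}
U_{c+\delta}(x+\Lambda_R,0)&\ge U_c(x+\Lambda_{2R},\eps R^{d+1})-\delta,\\
V_{c-\delta}(x+\Lambda_R,0)&\ge V_c(x+\Lambda_{2R},\eps R^{d+1})-\delta.
\end{align*}
\end{theorem}

Since $|\Lambda_{2R}|$ is of order $R^{d+1}$, the right-hand sides allow a positive density of discrepancies, placed in an arbitrary way.

\section{Proofs of Theorem \ref{th_structure} and Corollary \ref{cor}}\label{sec_structure}

\subsection{Coupling and block estimates}\label{sec_tools}

Nothing in this subsection depends on Theorem \ref{th_reg}. For $\varphi:\Z^d\to\R$, let
\[
\nabla_1\varphi(x)=\varphi(x)-\varphi(x-e_1),\qquad
\mathcal A\varphi(x)=\sum_{z:\,z_\perp\ne0}p(z)[\varphi(x+z)-\varphi(x)].
\]
We write $|\nabla^2\varphi|(x)$ for the largest absolute second difference of $\varphi$ within a fixed distance of $x$, determined by the range of $p$. The same quantity restricted to direction $e_1$ is $|\nabla_1^2\varphi|(x)$. By (A2), $|\mathcal A\varphi|\le C|\nabla^2\varphi|$.

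To a pair $(\eta,\xi)$ we associate the discrepancy field $w=(\eta-\xi)^+$ and its current
\[
J(x)=\sum_{z:\,z_\perp=0}z_1p(z)\big\{w(x)\one_{\eta(x+z)=\xi(x+z)=0}-w(x+z)\one_{\eta(x)=\xi(x)=1}\big\}.
\]
We have $J=j(\eta,\cdot)-j(\xi,\cdot)$ if $\xi\le\eta$, and in all cases
\begin{equation}\label{Jbound}
|J(x)|\le C\sum_{|z|\le C}w(x+z).
\end{equation}
If $\varphi$ is summable or $w$ has finite support, then
\begin{equation}\label{balance}
\tilde L\langle\varphi,w\rangle=\langle\nabla_1\varphi,J\rangle+\langle\mathcal A\varphi,w\rangle-\langle\varphi,a\rangle+O\big(\langle|\nabla_1^2\varphi|,w\rangle\big).
\end{equation}
Here $a(x)\ge0$ is a local function, independent of $\varphi$, which vanishes when the pair is ordered.

To check \eqref{balance}, note that moves of discrepancies along the axis give the first and last terms, and annihilations along the axis contribute to $a$. Now let $z_\perp\ne0$ and $w(x)=1$. If $\eta(x+z)=\xi(x+z)$, then by (A2) the discrepancy moves to $x+z$ at rate $p(z)$, whatever the common value. If $w(x+z)=1$, the two corresponding terms of $\langle\mathcal A\varphi,w\rangle$ cancel. If $x+z$ carries an opposite discrepancy, both disappear at rate $2p(z)$, and we write $-2\varphi(x)=[\varphi(x+z)-\varphi(x)]-\varphi(x)-\varphi(x+z)$.

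\begin{lemma}\label{lem_prop}
For $T\ge1$ and a finite nonempty set $B$, let
\[
d_T(x,B)=\min_{y\in B}\big(|x_1-y_1|/T+|x_\perp-y_\perp|/\sqrt T\big).
\]
For all initial configurations and $t\le T$,
\[
\E\sum_{x\in B}w_t(x)\le C\sum_x e^{-d_T(x,B)}w_0(x).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem_prop}]
Mollify $e^{-d_T(\cdot,B)}$ at scale $T$ in $x_1$ and $\sqrt T$ in $x_\perp$. The resulting function $\varphi$ is comparable to $e^{-d_T(\cdot,B)}$, and $|\nabla_1\varphi|+|\nabla^2\varphi|\le C\varphi/T$. By \eqref{Jbound}--\eqref{balance}, $\tilde L\langle\varphi,w\rangle\le CT^{-1}\langle\varphi,w\rangle$. Gronwall's lemma concludes.
\end{proof}

For $\ell\ge1$, define the probability weights
\[
q_\ell(i)=\ell^{-2}(\ell-|i|)^+,\qquad g_\ell(x)=\prod_{i=1}^d q_\ell(x_i)\le\ell^{-d}.
\]
The differences of order $k\le2$ of $q_\ell*q_\ell$ are $O(\ell^{-1-k})$. A bar denotes convolution with $g_\ell$, and we set
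\[
\mathcal E(\eta,x)=\overline{j(\eta,\cdot)}(x)-f(\bar\eta(x)).
\]
For a probability measure $\lambda$, let $\lambda^{x,y}$ be its image under $\eta\mapsto\eta^{x,y}$, and let
\[
D_{x,y}(\lambda)=\int\big(\sqrt{d\lambda}-\sqrt{d\lambda^{x,y}}\big)^2 .
\]
With $F^{x,y}(\eta)=F(\eta^{x,y})$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{hellinger}
|\lambda(F)-\lambda(F^{x,y})|^2\le2D_{x,y}(\lambda)\,\lambda\big(F^2+(F^{x,y})^2\big).
\end{equation}
The next lemma is a quantitative form of the block estimates of \cite{GPV}. It is proved in Appendix \ref{app}.

\begin{lemma}\label{lem_entropy}
Let $0<c<1$, and let the initial law of the process have density at most $e^H$ with respect to $\nu_c$. Let $\lambda$ be the law of the process at an independent uniform time in $[0,T]$. Then, for every $v\in\Z^d$ and finite set $B$,
\begin{align}
\sum_xD_{x,x+v}(\lambda)&\le C|v|^2H/T,\label{dirichlet}\\
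\sum_{x\in B}\lambda\big(\mathcal E(\eta,x)^{16}\big)&\le C\big(\ell^2H/T+|B|\ell^{-8d}\big),\label{oneblock}\\
\sum_{x\in B}\lambda\big([\bar\eta(x+v)-\bar\eta(x)]^{16}\big)&\le C\big(|v|^2H/T+|B|\ell^{-8d}\big),\label{twoblock}
\end{align}
where $C$ depends only on $p$.
\end{lemma}

For pairs that are not ordered, we use the qualitative argument of \cite{Rez}.

\begin{lemma}\label{lem_order}
For each $R$, let $(\eta_t,\xi_t)$ be a coupled process with arbitrary initial law. Let $M>0$ and $T_R\to\infty$. Call a field \emph{negligible} if its expected absolute value, averaged over $[0,T_R]\times\Lambda_{MR}$, vanishes as $R\to\infty$ and then $\ell\to\infty$. Then
\begin{equation}\label{negligible}
\bar w-(\bar\eta-\bar\xi)^+\qquad\text{and}\qquad\bar J-(1-\bar\eta-\bar\xi)\bar w
\end{equation}
are negligible. If the law of $\eta_0$ is $\le\nu_c$, then $[\bar J-(1-2c)\bar w]^-$ is negligible. If the law of $\xi_0$ is $\ge\nu_c$, then $[\bar J-(1-2c)\bar w]^+$ is negligible.
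\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem_order}]
Any limit point of the space-time averaged laws is shift-invariant and invariant for $\tilde L$. By (F2) it is supported on ordered pairs. On $\{\eta\le\xi\}$, both fields in \eqref{negligible} vanish. On $\{\xi\le\eta\}$, the first vanishes and the second equals $\mathcal E(\eta,\cdot)-\mathcal E(\xi,\cdot)$. By (F1), this has $L^1$ norm at most $C\ell^{-d/2}$.

For the last two statements, note that $1-2\bar\eta\le1-\bar\eta-\bar\xi\le1-2\bar\xi$ wherever $\bar\eta\ge\bar\xi$. Moreover, the respective assumptions give $\E(\bar\eta_t-c)^+\le\ell^{-d/2}$ and $\E(c-\bar\xi_t)^+\le\ell^{-d/2}$.
\end{proof}

Extremality enters only through the following lemma.

\begin{lemma}\label{lem_01}
Let $\mu\in\mathcal I_e$. If $\limsup_{R\to\infty}U_c(\Lambda_R,0)>0$, then $\mu\le\nu_c$. If $\limsup_{R\to\infty}V_c(\Lambda_R,0)>0$, then $\nu_c\le\mu$.
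\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem_01}]
By \eqref{symmetry} it is enough to treat $U_c$. By compactness, some coupling of $\mu$ and $\nu_c$ gives positive mass to $\{\eta\le\zeta\}$. This set is closed and absorbing. Hence it also has positive mass under a Ces\`aro limit of the coupled evolution, which is invariant and has the same marginals.

Condition this limit on $\{\eta\le\zeta\}$. The result is again invariant. Its marginals $\mu'\le\nu'$ belong to $\mathcal I$, and have bounded densities with respect to $\mu$ and $\nu_c$. Extremality gives $\mu'=\mu$. If $0<c<1$, letting $T\to\infty$ in \eqref{dirichlet} shows that $\nu'$ is exchangeable, so $\nu'=\nu_c$ by de Finetti's theorem. For other values of $c$, $\nu_c$ is a Dirac mass and $\nu'=\nu_c$ is obvious.
\end{proof}

\subsection{The upstream state}

For $\mu\in\mathcal I_e$, define
\[
\rho_-=\max\{c\in[0,1]:\nu_c\le\mu\},\qquad\rho_+=\min\{c\in[0,1]:\mu\le\nu_c\}.
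\]
These exist because stochastic order is weakly closed. Theorem \ref{th_structure} will follow from the next statement.

\begin{proposition}\label{prop_up}
Let $\mu\in\mathcal I_e$ with $\rho_-<1/2$. For every compact set $\mathcal K\subset\{X\in\R^d:X_1<0\}$,
\[
\lim_{R\to\infty}R^{-d-1}\sum_{x:\,x^R\in\mathcal K}\big[\mu(\eta(x))-\rho_-\big]=0.
\]
\end{proposition}

Its proof uses the fact that a small macroscopic cell with high mean density contains almost no region of low density. For $\theta\in(0,1)$, let
\[
\Gamma_{\theta,R}=\{x\in\Z^d:\ |x_1|\le\theta^3R^2,\ |x_\perp|\le\theta R\},
\]
and let $[F](x)$ denote the average of $F$ over $x+\Gamma_{\theta,R}$.

\begin{proposition}\label{prop_osc}
Let $\mu\in\mathcal I$ and $0\le c<c'\le1$. There is a coupling $(\eta,\zeta)$ of $\mu$ and $\nu_c$ such that $P=(\zeta-\eta)^+$ satisfies
\[
\lim_{\theta\to0}\ \limsup_{R\to\infty}\ \Av_{x\in\Lambda_R}\E\big\{[P](x)\,([\eta](x)-c')^+\big\}=0.
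\]
\end{proposition}

We write
\[
\Delta_\perp=\tfrac12\sum_zp(z)(z_\perp\cdot\nabla_{X_\perp})^2,\qquad\psi(X_\perp)=\prod_{i=2}^d(\cosh X_i)^{-1}.
\]
The first and second derivatives of $\psi$ are bounded in absolute value by $C\psi$.

\begin{proof}[Proof of Theorem \ref{th_structure}]
We first show that $\rho_-+\rho_+<1$ implies $\rho_-=\rho_+$. In this case $\rho_-<1/2$. Taking a Ces\`aro limit, we obtain an invariant coupling $(\eta,\zeta)$ of $\mu$ and $\nu_{\rho_-}$ with $\zeta\le\eta$. Let $w=\eta-\zeta$. View $\E w(x)$ and $\E J(x)$ as step functions of $X=x^R$, and let $(u,\mathcal J)$ be a weak-$*$ limit point in $L^\infty(\R^d)$ as $R\to\infty$.

By stationarity and \eqref{balance}, $\partial_1\mathcal J=\Delta_\perp u$ in the sense of distributions. By \eqref{negligible}, \eqref{Jbound} and $\mu\le\nu_{\rho_+}$,
\[
0\le(1-\rho_--\rho_+)\,u\le\mathcal J\le Cu.
\]
Hence $N(X_1)=\int\mathcal J\psi\,dX_\perp$ has a Lipschitz version, and $N'=\int u\,\Delta_\perp\psi\,dX_\perp\le CN$. By Proposition \ref{prop_up}, $N$ vanishes on $(-\infty,0)$. Therefore $N\equiv0$ and $u\equiv0$.

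It follows that $\E\sum_{\Lambda_{2R}}w=o(R^{d+1})$, so $U_{\rho_-}(\Lambda_{2R},\eps R^{d+1})\to1$ for every $\eps>0$. Theorem \ref{th_reg} and Lemma \ref{lem_01} give $\mu\le\nu_{\rho_-+\delta}$ for every $\delta\in(0,1)$. Thus $\rho_+=\rho_-$ and $\mu=\nu_{\rho_-}$. By \eqref{symmetry}, $\mu$ is also Bernoulli if $\rho_-+\rho_+>1$.

If $\mu$ is not Bernoulli, we therefore have $\rho:=\rho_-<1/2$ and $\rho_+=1-\rho$, which is (i). Let $|x|\to\infty$ with $x_1\le-\alpha|x_\perp|^2$, and set $R=|x_1|^{1/2}/4$. The image of $x+\Lambda_{2R}$ under $y\mapsto y^R$ stays in a fixed compact subset of $\{X_1<0\}$. Using an ordered coupling and Proposition \ref{prop_up}, we get $U_\rho(x+\Lambda_{2R},\eps R^{d+1})\to1$ for every $\eps>0$. By Theorem \ref{th_reg}, $\limsup\mu(\eta(x+z))\le\rho+2\delta$ for every fixed $z$ and $\delta$. Since $\nu_\rho\le\tau_x\mu$, this implies $\tau_x\mu\to\nu_\rho$. The downstream limit follows from \eqref{symmetry}.
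\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Choquet's theorem, $\mu$ is a mixture of elements of $\mathcal I_e$. Theorem \ref{th_structure} and dominated convergence give the exchangeable limits $\mu_\pm$. To the difference $\mu_+(\eta(0))-\mu_-(\eta(0))$, a Bernoulli component contributes $0$ and a shock contributes $1-2\rho>0$. This proves the criterion, and hence (a) and (b). If shocks have positive weight, the mixture $\mu_+$ charges densities above $1/2$, and $\mu_-$ charges densities below $1/2$. This is incompatible with (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_up}]
The summands are nonnegative. Suppose the statement fails. We shall show that $\rho_-$ can be increased.

Multiplying $R$ by a constant, we may assume that $\mathcal K\subset\{-1/2\le X_1\le-3\alpha,\ |X_\perp|\le1/2\}$ for some $\alpha>0$. From now on, $R\to\infty$ along a sequence on which the normalized sum stays bounded away from $0$.

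\medskip\noindent
\emph{Step 1: an upstream box where $\mu$ dominates a higher density.}
Let $B_R=\Lambda_R\cap\{x_1\le-2\alpha R^2\}$. There exists $\gamma>0$ such that, for every small $\theta$ and large $R$,
\[
\Av_{x\in B_R}\mu([\eta](x))\ge\rho_-+5\gamma .
\]
The events $\Omega_x=\{[\eta](x)\ge\rho_-+4\gamma\}$ thus have average probability at least $\gamma$. So $\mu(\Omega_x)\ge\gamma/2$ for a fraction at least $\gamma/2$ of the sites of $B_R$.

Apply Proposition \ref{prop_osc} with $c=\rho_-+2\gamma$ and $c'=\rho_-+3\gamma$. For large $R$, one of these sites satisfies $\E\{\one_{\Omega_x}[P](x)\}\le\omega(\theta)$, where $\omega(\theta)\to0$ as $\theta\to0$. Put $s=\theta^2$. For small $\theta$, at least $|\Gamma_{\theta,R}|/2$ translates of $\Lambda_{2sR}$ are contained in $x+\Gamma_{\theta,R}$. By averaging, one of them, say $y+\Lambda_{2sR}$, satisfies
\[
\E\Big\{\one_{\Omega_x}\sum_{y+\Lambda_{2sR}}P\Big\}\le2\omega(\theta)|\Lambda_{2sR}|.
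\]
Let $\eps$ correspond to $\delta=\gamma/8$ in Theorem \ref{th_reg}. By Markov's inequality, we can fix $\theta$ so small that $V_c(y+\Lambda_{2sR},\eps(sR)^{d+1})\ge\gamma/4$ and $y_1\le-\alpha R^2$. Then
\begin{equation}\label{seed}
V_{\rho_-+\gamma}(y+\Lambda_{sR},0)\ge\gamma/8 .
\end{equation}
The site $y\in\Lambda_{2R}$ depends on $R$. Along a subsequence, $y^R\to Y$ with $Y_1<0$.

\medskip\noindent
\emph{Step 2: transport to the origin.}
Let $v=1-2\rho_->0$ and $t_*=|Y_1|/v$. Choose $\beta\in(0,\gamma]$ with $2\beta t_*\le s^2/8$. Let $\xi_0$ have a product law, with density $\rho_-+\beta$ in the tube $\{|x_\perp-y_\perp|\le sR/2\}$ and $\rho_-$ elsewhere. Couple it with $\zeta_0\sim\nu_{\rho_-}$ and $\eta_0\sim\mu$ so that $\zeta_0\le\xi_0$ and $\zeta_0\le\eta_0$. Run the three processes, and set $w=(\xi-\eta)^+\le\xi-\zeta$.

The law of $\xi_t$ is invariant under shifts along the axis, so axial jumps do not affect its mean. By (A2), this mean solves $\partial_t\E\xi_t=\mathcal A\,\E\xi_t$. Hence
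\begin{equation}\label{heat}
\E\xi_t(x)=\rho_-+\beta\,\Prob\big(|x_\perp+W_t-y_\perp|\le sR/2\big),
\end{equation}
where $W$ is the symmetric random walk that jumps by $z_\perp$ at rate $p(z)$. Its covariance is nondegenerate by (A1).

Let $\sigma$ be an independent uniform time in $[0,R]$. Since $\eta_\sigma\sim\mu$, we can use \eqref{seed} to construct, from $\eta_\sigma$ and independent randomness, a configuration $\zeta^*\sim\nu_{\rho_-+\beta}$ such that the event
\[
\Omega=\{\zeta^*\le\eta_\sigma\text{ on }y+\Lambda_{sR}\}
\]
has probability at least $\gamma/8$. We claim that
\begin{equation}\label{slab}
\E\Big\{\one_\Omega\sum_{x:\,|x_1-y_1|\le s^2R^2/2}w_\sigma(x)\Big\}=o(R^{d+1}).
\end{equation}
By \eqref{heat}, the sites with $|x_\perp-y_\perp|\ge3sR/4$ contribute at most $CR^{d+1}\Prob(|W_\sigma|\ge sR/4)=o(R^{d+1})$. For the other sites, Lemma \ref{lem_order} allows us to replace $w_\sigma$ by $(\bar\xi_\sigma-\bar\eta_\sigma)^+$. On $\Omega$ this is at most $(\bar\xi_\sigma-\bar\zeta^*)^+$. The latter has mean $O(\ell^{-d/2})$, because the law of $\xi_\sigma$ is $\le\nu_{\rho_-+\beta}$. This proves \eqref{slab}.

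Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,s^2/4]$ and to $0$ on $[s^2/3,\infty)$. For $t\in[0,t_*]$, set
\[
\phi(t,X)=\chi\big(|X_1-Y_1-vt|+2\beta t\big)\,\psi(X_\perp).
\]
This function is smooth, and $\partial_t\phi+b\,\partial_1\phi\le0$ for every $b\in[v-2\beta,v]$. By Lemma \ref{lem_order}, $(v-2\beta)\bar w\le\bar J\le v\bar w$ up to negligible terms. Therefore \eqref{balance} shows that
\[
N_R(t)=R^{-d-1}\,\E\Big\{\one_\Omega\sum_x\phi(t,x^R)\,w_{\sigma+tR^2}(x)\Big\}
\]
satisfies $N_R(t)\le N_R(0)+C\int_0^tN_R+o(1)$, uniformly on $[0,t_*]$. Here the sites outside $\Lambda_{MR}$ are controlled by the decay of $\psi$, letting $M\to\infty$ last. By \eqref{slab} and Gronwall's lemma, $N_R(t_*)\to0$. With $\sigma'=\sigma+t_*R^2$, we obtain
\begin{equation}\label{arrived}
\E\Big\{\one_\Omega\sum_{\Lambda_{sR/3}}(\xi_{\sigma'}-\eta_{\sigma'})^+\Big\}=o(R^{d+1}).
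\end{equation}

\medskip\noindent
\emph{Step 3: domination near the origin.}
Let $R'=sR/6$. By \eqref{heat} and the central limit theorem, there is $\beta'>0$ such that, for large $R$, $\E\xi_t\ge\rho_-+4\beta'$ on $\Lambda_{2R'}$ for all $t\in[t_*R^2,t_*R^2+R]$.

For such $t$ and any $B\subset\Lambda_{2R'}$, we bound the variance of $F(\xi_t)=\sum_B\xi_t$. By Lemma \ref{lem_prop}, for $t'\le t$, changing the configuration at $z$ changes $e^{t'L}F$ by at most $Ce^{-d_t(z,B)}$. Apply the Efron--Stein inequality to $e^{tL}F(\xi_0)$, and compute the quadratic variation of the martingale $t'\mapsto e^{(t-t')L}F(\xi_{t'})$. This gives
\[
\mathrm{Var}\,F(\xi_t)\le C(1+t)\sum_ze^{-2d_t(z,B)}\le CR^{d+3},
\]
which is $o(R^{2d+2})$ because $d\ge2$.

Now let brackets denote averages over the cells $\Gamma_{\theta',R'}$, for a new small parameter $\theta'$, and write $\eta=\eta_{\sigma'}\sim\mu$. The variance bound and \eqref{arrived} show that, for every fixed $\theta'$,
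\[
\Av_{x\in\Lambda_{R'}}\E\big\{\one_\Omega\,(\rho_-+4\beta'-[\eta](x))^+\big\}\to0.
\]
Attach to $\eta$ the coupling of Proposition \ref{prop_osc}, now with $c=\rho_-+2\beta'$ and $c'=\rho_-+3\beta'$. Its discrepancy field $P$ satisfies
\[
\beta'[P]\le[P]\,([\eta]-c')^++(\rho_-+4\beta'-[\eta])^+,\qquad\sum_{\Lambda_{R'/2}}P\le\sum_{\Lambda_{R'}}[P].
\]
Letting $R\to\infty$ and then $\theta'\to0$, we get $\E\{\one_\Omega\sum_{\Lambda_{R'/2}}P\}=o(R^{d+1})$. Hence, for every $\eps>0$, eventually $V_c(\Lambda_{R'/2},\eps(R'/4)^{d+1})\ge\gamma/9$. Theorem \ref{th_reg} with $\delta=\min(\beta',\gamma/10)$ gives
\[
\limsup_R V_{\rho_-+\beta'}(\Lambda_{R'/4},0)>0 .
\]
By Lemma \ref{lem_01}, $\nu_{\rho_-+\beta'}\le\mu$. This contradicts the definition of $\rho_-$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_osc}]
By a Ces\`aro limit, choose a triple $(\eta,\zeta,\zeta')$ whose law is invariant for $\tilde L$ and has marginals $\mu,\nu_c,\nu_{c'}$. Let $P=(\zeta-\eta)^+$ and $Q=(\eta-\zeta')^+$. Denote their currents by $J_P,J_Q$ and their annihilation terms by $a_P,a_Q$. Put
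\[
\Xi(x,y)=J_P(x)Q(y)-P(x)J_Q(y).
\]
Let $\varphi(x)$ be a fixed smooth function of $x^R$ with $\one_{\Lambda_{2R}}\le\varphi\le\one_{\Lambda_{3R}}$. Stationarity and \eqref{balance} give
\begin{equation}\label{annihilation}
\E\langle\varphi,a_P+a_Q\rangle\le CR^{d-1}.
\end{equation}
Set $m=\lceil4\theta R\rceil$ and $h=\lceil4\theta^3R^2\rceil$, so that $h\ge m$ for large $R$. Let $G=g_m*g_m$. Let $\hat G$ be obtained from $G$ by replacing its first factor $q_m*q_m$ by $q_h*q_h$. For a kernel $k$, write
\[
\Sigma(k)=R^{-d-1}\,\E\sum_{x,y}\varphi(x)\varphi(y)k(x-y)\Xi(x,y).
\]

\medskip\noindent
\emph{Step 1: comparison of $\Sigma(G)$ and $\Sigma(\hat G)$.}
Let $K$ be the finitely supported solution of $\nabla_1K=G-\hat G$. It satisfies
\[
|K|\le m^{1-d},\qquad\sum|K|\le Ch,\qquad\sum|\nabla^2K|\le C(h/m^2+1/m),
\]
and its first differences have $\ell^1$ norm at most $Ch/m$. Let $\Phi(x,y)=\varphi(x)\varphi(y)K(x-y)$ and $I=\sum_{x,y}\Phi(x,y)P(x)Q(y)$. By stationarity, $\E\tilde LI=0$.

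We compute $\tilde LI$ by applying \eqref{balance} in each variable. The current terms in which $\nabla_1$ falls on $K$ have expectation $R^{d+1}\Sigma(G-\hat G)$, up to second differences of $K$. After division by $R^{d+1}$, the remaining expectations are bounded as follows:
\begin{itemize}
\item terms in which $\nabla_1$ falls on $\varphi$ give $O(h/R^2)$;
\item second differences give $O(h/m^2+1/m)$;
\item annihilation terms give $O(h/R^2)$, by \eqref{annihilation};
\item the correction for clock rings that change both $P$ and $Q$ gives $O(m^{1-d})$.
\end{itemize}
Hence $\limsup_R|\Sigma(G)-\Sigma(\hat G)|\le C\theta$.

\medskip\noindent
\emph{Step 2: $\Sigma(G)$ is small.}
A bounded shift of $x$ or $y$ changes the weight $\varphi(x)\varphi(y)G(x-y)$ by $o(R^{d+1})$ in $\ell^1$ norm. By \eqref{Jbound}, to bound $|\Sigma(G)|$ we may therefore replace $|\Xi(x,y)|$ by $C\bar P(x)\bar Q(y)$, for any fixed $\ell$. By Lemma \ref{lem_order}, we may further replace $\bar P(x)\bar Q(y)$ by
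\[
(c-\bar\eta(x))^+(\bar\eta(y)-c')^+\le|\bar\eta(x)-\bar\eta(y)|,
\]
with an error that vanishes as $R\to\infty$ and then $\ell\to\infty$.

Let $M>4$ and $\eta_0\sim\mu$. Let $\xi_0$ agree with $\eta_0$ on $\Lambda_{MR}$, and be an independent sample of $\nu_{1/2}$ outside. By Lemma \ref{lem_prop},
\[
\E\sum_{\Lambda_{4R}}|\eta_t-\xi_t|\le Ce^{-M/2}R^{d+1}\qquad\text{for }t\le R^2 .
\]
We apply \eqref{twoblock} to $\xi$, with $H=|\Lambda_{MR}|\log2$, $T=R^2$ and $|v|\le2m$. Since $\eta_t\sim\mu$, H\"older's inequality gives
\[
\limsup_R|\Sigma(G)|\le Ce^{-M/2}+C(M^{d+1}\theta^2)^{1/16}.
\]
As $M$ is arbitrary, the left side vanishes as $\theta\to0$.

\medskip\noindent
\emph{Step 3: $\Sigma(\hat G)$ controls the overlap of $P$ and $Q$.}
Let $\Psi_Q=\varphi\cdot(\hat G*(\varphi Q))$, and define $\Psi_P$ similarly. These random functions take values in $[0,1]$, vanish outside $\Lambda_{3R}$, and have increments $O(1/m)$. We have
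\[
R^{d+1}\Sigma(\hat G)=\E\langle\Psi_Q,J_P\rangle-\E\langle\Psi_P,J_Q\rangle,\qquad\langle\Psi_Q,P\rangle=\langle\Psi_P,Q\rangle .
\]
By Lemma \ref{lem_order}, $\bar J_P\ge(1-2c)\bar P$ and $\bar J_Q\le(1-2c')\bar Q$ up to negligible terms. Therefore
\[
\Sigma(\hat G)\ge2(c'-c)R^{-d-1}\E\langle\Psi_Q,P\rangle-o(1).
\]
On $\Gamma_{\theta,R}-\Gamma_{\theta,R}$ we have $\hat G\ge(C|\Gamma_{\theta,R}|)^{-1}$. Hence $\sum_{\Lambda_R}[P][Q]\le C\langle\Psi_Q,P\rangle$. Finally, $[Q]\ge([\eta]-[\zeta'])^+$, and $[\zeta'](x)\to c'$ in $L^1$, uniformly in $x$. Together with Steps 1 and 2, this proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{th_reg}}\label{sec_reg}

In this section $\delta$ is fixed, and constants may depend on it. Given $R$ and a small $\eps\ge R^{-d-1}$, we set
\begin{equation}\label{parameters}
n=\eps R^{d+1},\quad\theta=\eps^{1/(2d+2)},\quad\kappa=\theta^{1/200},\quad T=\theta R^2,\quad\ell=\lceil\theta R\rceil .
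\end{equation}
Then $n\ge1$ and $\theta\ge R^{-1/2}$. In particular $R$ is large when $\eps$ is small, and
\begin{equation}\label{sizes}
\ell\ge R^{1/2},\qquad\ell^2/T\le4\theta,\qquad n\ell^{-d-1}\le\theta,\qquad\kappa^4\ell^d\ge R^{1/2}.
\end{equation}

\subsection{The iteration}

The following proposition says that a small increase of the reference density absorbs most of any $n$ additional particles.

\begin{proposition}\label{prop_absorb}
Let $c\in[\delta/4,1-\delta/4]$ and $\zeta_0\sim\nu_c$. Let $A\subset\Lambda_{2R}$ be a random set with $|A|\le n$, which may depend on $\zeta_0$. Start the process from $\xi_0=\zeta_0\vee\one_A$, and let $\lambda$ be its law at an independent uniform time in $[0,T]$. If $\eps$ is small enough, depending only on $\delta$ and $p$, there is a coupling $(\xi,\zeta^*)$ of $\lambda$ and $\nu_{c+5\kappa}$ such that
\[
\E\sum_{\Lambda_{2R}}(\xi-\zeta^*)^+\le C\kappa^3n .
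\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th_reg}]
Using shifts and \eqref{symmetry}, it is enough to treat $U_c$ with $x=0$. We first show that, for small $\eps\ge R^{-d-1}$, $c\in[\delta/4,1-\delta/4]$ and $r\in[1,2]$,
\begin{equation}\label{step}
U_{c+5\kappa}(\Lambda_{(r-\kappa)R},\kappa n)\ge U_c(\Lambda_{rR},n)-\kappa .
\end{equation}
Take a coupling $(\eta_0,\zeta_0)$ that attains $U_c(\Lambda_{rR},n)$, and let $\Omega$ be the corresponding event. Set $A=\{x\in\Lambda_{rR}:\eta_0(x)>\zeta_0(x)\}$ on $\Omega$, and $A=\emptyset$ otherwise. On $\Omega$, we have $\eta_0\le\xi_0$ in $\Lambda_{rR}$.

Every site outside $\Lambda_{rR}$ is at $d_T$-distance at least $\kappa\theta^{-1/2}=\kappa^{-99}$ from $B=\Lambda_{(r-\kappa)R}$. Also $\sum_xe^{-d_T(x,B)/2}\le CR^{d+1}$. So Lemma \ref{lem_prop} gives, for $t\le T$,
\[
\E\Big\{\one_\Omega\sum_B(\eta_t-\xi_t)^+\Big\}\le CR^{d+1}\exp(-\kappa^{-99}/2)\le\kappa^3n ,
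\]
because $\eps$ is a fixed power of $\kappa$. Now take $t$ uniform in $[0,T]$, and attach to $\xi_t$ the configuration $\zeta^*$ of Proposition \ref{prop_absorb}. Then $(\eta_t,\zeta^*)$ is a coupling of $\mu$ and $\nu_{c+5\kappa}$, and
\[
\E\Big\{\one_\Omega\sum_B(\eta_t-\zeta^*)^+\Big\}\le C\kappa^3n\le\kappa^2n .
\]
Markov's inequality yields \eqref{step}.

The theorem is trivial if $c+\delta\ge1$. Otherwise, we iterate \eqref{step} from $c_0=c+\delta/2$, $r_0=2$ and $\eps_0=\eps$, with
\[
c_{i+1}=c_i+5\kappa_i,\qquad r_{i+1}=r_i-\kappa_i,\qquad\eps_{i+1}=\kappa_i\eps_i ,
\]
where $\kappa_i$ is associated with $\eps_i$ by \eqref{parameters}. For small $\eps$ we have $\sum_i\kappa_i\le\delta/20$, so $c_i\in[\delta/2,c+3\delta/4]$ and $r_i\ge1$ for all $i$. We stop at the first $i$ such that $\eps_iR^{d+1}<1$. Since the number of discrepancies is an integer,
\[
U_{c+\delta}(\Lambda_R,0)\ge U_{c_i}(\Lambda_{r_iR},\eps_iR^{d+1})\ge U_c(\Lambda_{2R},\eps R^{d+1})-\delta .\qedhere
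\]
\end{proof}

\subsection{Proof of Proposition \ref{prop_absorb}}

We need to turn bounds on block densities into a sitewise coupling. We use a sequential coupling, as in \cite{Mar}, in which a random set of sites is left unrevealed.

\begin{lemma}\label{lem_couple}
Let $\lambda,H,T$ be as in Lemma \ref{lem_entropy}, and let $B$ be finite. Let $b\ge0$ and $\kappa>0$ satisfy $b+2\kappa\le1$. There is a coupling $(\xi,\zeta)$ of $\lambda$ and $\nu_{b+2\kappa}$ such that
\[
\E\sum_B(\xi-\zeta)^+\le\sum_{x\in B}\lambda(\bar\xi(x)>b)+C\kappa^{-3}\ell^2H/T+C\kappa^{-1}|B|e^{-\kappa^4\ell^d/8}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem_couple}]
Let $S$ contain each site independently with probability $\kappa$, and fix an order on $B$. Given $S$, we sample $\xi\sim\lambda$ as follows. For successive $x\in B\setminus S$, let $\pi_x$ be the $\lambda$-probability that $\xi(x)=1$, conditioned on the values at the earlier sites of $B\setminus S$. With independent uniform variables $u_x$, set
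\[
\xi(x)=\one_{u_x\le\pi_x},\qquad\zeta(x)=\one_{u_x\le b+\kappa}.
\]
Complete $\xi$ according to its conditional law, and set $\zeta=1$ on $B\cap S$. Then $\xi$ is independent of $S$. On $B$, the field $\zeta$ is Bernoulli with density at most $b+2\kappa$, so it can be increased and extended to a sample of $\nu_{b+2\kappa}$.

Fix $x\in B$, and let $G$ be the indicator of $\{x\notin S,\ \pi_x>b+\kappa\}$. Then
\begin{equation}\label{mismatch}
\Prob(\xi(x)>\zeta(x))\le\E\{G\,(\xi(x)-b-\kappa)\}.
\end{equation}
Given $S$, the variable $G$ depends neither on $\xi(x)$ nor on $\xi(y)$ for $y\in S$. By \eqref{hellinger}, for $y\in S$,
\[
\E\{G(\xi(x)-\xi(y))\mid S\}\le2\big(D_{x,y}(\lambda)\,\E\{G\mid S\}\big)^{1/2}.
\]
Define
\[
Z=\kappa^{-1}\sum_{y\in S}g_\ell(y-x),\qquad Z'=\kappa^{-1}\sum_{y\in S}g_\ell(y-x)\xi(y),
\]
and $D(x)=\sum_yg_\ell(y-x)D_{x,y}(\lambda)$. Summing over $y$ and using Jensen's inequality, we get
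\[
\E\{G(Z\xi(x)-Z')\}\le2\kappa^{-1}(D(x)\,\E G)^{1/2}\le\tfrac\kappa2\E G+2\kappa^{-3}D(x).
\]
By Hoeffding's inequality conditionally on $\xi$, we have $|Z-1|\le\kappa/4$ and $|Z'-\bar\xi(x)|\le\kappa/4$ outside an event of probability at most $4e^{-\kappa^4\ell^d/8}$. Since $0\le Z,Z'\le\kappa^{-1}$,
\[
\E\{G(\xi(x)-\bar\xi(x)-\kappa)\}\le2\kappa^{-3}D(x)+C\kappa^{-1}e^{-\kappa^4\ell^d/8}.
\]
Moreover $\E\{G(\bar\xi(x)-b)\}\le\lambda(\bar\xi(x)>b)$. Insert these two bounds in \eqref{mismatch}, sum over $x$, and use \eqref{dirichlet}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_absorb}]
Choose $\zeta'_0\sim\nu_{c+\kappa}$ with $\zeta'_0\ge\zeta_0$, and set $\xi'_0=\zeta'_0\vee\one_A$. Run the four processes together. At all times $\zeta\le\zeta'$ and $\xi\le\xi'$. The fields
\[
P=\xi-\zeta\ge0,\qquad Q=\xi'-\zeta'\ge0
\]
have conserved total masses, each at most $n$. Below, $\mathbf E$ denotes expectation followed by averaging over $t\in[0,T]$.

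\medskip\noindent
\emph{Step 1: replacement of the currents.}
The set $A$ takes at most $(e|\Lambda_{2R}|/n)^n$ values. For a deterministic set $A'$, the law of $\zeta_0\vee\one_{A'}$ has density at most $c^{-|A'|}$ with respect to $\nu_c$. Summing over $A'$, we see that the law of $\xi_0$ has density at most $e^H$, with
\[
H=Cn\log(1/\eps).
\]
The same holds for $\xi'_0$ with respect to $\nu_{c+\kappa}$, and trivially for $\zeta_0$ and $\zeta_0'$.

Let $\mathcal R(x)$ be the sum of $|\mathcal E(\cdot,x)|$ over the four configurations. By \eqref{oneblock} and \eqref{sizes},
\[
\mathbf E\sum_{|x|\le R^3}\mathcal R(x)^{16}\le C\big(\theta n\log(1/\eps)+R^{-d}\big)\le\theta^{1/2}n .
\]
Discrepancies start in $\Lambda_{2R}$ and make bounded jumps at bounded rates. Hence $\mathbf E\sum_x|x|(\bar P+\bar Q)(x)\le CnR^2$. We use this bound for $|x|>R^3$. For $|x|\le R^3$ we use H\"older's inequality, together with $\bar P+\bar Q\le2$ and $\sum(\bar P+\bar Q)\le2n$. This gives
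\begin{equation}\label{error}
\mathbf E\langle\mathcal R,\bar P+\bar Q\rangle\le C\theta^{1/32}n+Cn/R\le C\theta^{1/32}n .
\end{equation}

\medskip\noindent
\emph{Step 2: the interaction functional.}
Let
\[
K(x)=\sum_{i\le x_1}(g_\ell*g_\ell)(i,x_\perp),\qquad I=\sum_{x,y}K(x-y)P(x)Q(y).
\]
We have $0\le K\le\ell^{1-d}$ and $|\nabla^2K|\le C\ell^{-d-1}$. Apply \eqref{balance} in each variable. Both pairs are ordered, so there is no annihilation. A clock ring that moves a discrepancy of $P$ and one of $Q$ adds a second difference of $K$, and such rings occur at total rate at most $Cn$. Therefore
\[
\tilde LI=\sum_x\big(\bar J_P\bar Q-\bar P\bar J_Q\big)(x)+O(n^2\ell^{-d-1}).
\]
Since $0\le I\le n^2\ell^{1-d}$ and $T\ge\ell^2$, integration over $[0,T]$ and \eqref{sizes} yield
\begin{equation}\label{interaction}
\mathbf E\sum_x\big(\bar J_P\bar Q-\bar P\bar J_Q\big)(x)\le Cn^2\ell^{-d-1}\le C\theta n .
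\end{equation}
Now $\bar J_P=(1-\bar\xi-\bar\zeta)\bar P+\mathcal E(\xi,\cdot)-\mathcal E(\zeta,\cdot)$, and similarly for $Q$. As $\bar\xi'\ge\bar\xi$,
\[
\bar J_P\bar Q-\bar P\bar J_Q\ge(\bar\zeta'-\bar\zeta)\bar P\bar Q-\mathcal R\,(\bar P+\bar Q).
\]
Combining this with \eqref{error} and \eqref{interaction}, we obtain
\begin{equation}\label{gain}
\mathbf E\sum_x\big((\bar\zeta'-\bar\zeta)\bar P\bar Q\big)(x)\le C\theta^{1/32}n\le C\kappa^6n .
\end{equation}
All summands on the left are nonnegative.

\medskip\noindent
\emph{Step 3: conclusion.}
At each site and time, $|\bar\zeta-c|\le\kappa/4$ and $|\bar\zeta'-c-\kappa|\le\kappa/4$ outside an event of probability at most $4e^{-\kappa^2\ell^d/8}$. When these bounds hold and $\bar\xi>c+3\kappa$, we have $\bar P\ge\kappa$, $\bar Q\ge\kappa$ and $\bar\zeta'-\bar\zeta\ge\kappa/2$. Hence \eqref{gain} and \eqref{sizes} give
\[
\sum_{x\in\Lambda_{2R}}\lambda\big(\bar\xi(x)>c+3\kappa\big)\le C\kappa^3n+CR^{d+1}e^{-\sqrt R/8}.
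\]
Apply Lemma \ref{lem_couple} with $b=c+3\kappa$ and $B=\Lambda_{2R}$. Its second term is at most $C\kappa^{-3}\theta n\log(1/\eps)\le\kappa^3n$. Since $n\ge1$ and $\kappa\ge R^{-1/400}$, the exponential terms are also at most $\kappa^3n$ for small $\eps$. This proves the proposition.
\end{proof}

\appendix
\section{Entropy estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{lem_entropy}]
\emph{Proof of \eqref{dirichlet}.}
Let $\mathcal D(\lambda)=\sum_{x,z}p(z)D_{x,x+z}(\lambda)$. Run the process on a large torus, starting from the corresponding marginal of the initial law. The relative entropy with respect to $\nu_c$ is initially at most $H$, and it decreases at rate at least $\mathcal D/2$ (see \cite[Appendix 1]{KL}). By convexity, the time-averaged law satisfies $\mathcal D\le2H/T$.

As the torus grows, these laws converge to $\lambda$. Each $D_{x,y}$ is the supremum of its values on finite marginals, and is therefore lower semicontinuous. Hence $\mathcal D(\lambda)\le2H/T$.

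By (A1), $0$ and $v$ are joined by a self-avoiding path of at most $C|v|$ steps $z$ with $p(z)+p(-z)>0$. The transposition of $x$ and $x+v$ is a product of transpositions along the translated path, each used at most twice. The Hellinger distance is a metric that is invariant under permutations of sites. So $D_{x,x+v}(\lambda)$ is at most $C|v|$ times the sum of $D(\lambda)$ over the bonds of that path. Summing over $x$ gives \eqref{dirichlet}.

\medskip\noindent
\emph{Proof of \eqref{oneblock} and \eqref{twoblock}.}
Let $\beta=C\ell^{-d}$. Consider a function $F=F_0+\sum_i\alpha_iG_i$ with $|F|\le1$ and $|F_0|\le\beta$, where $\alpha_i\ge0$, $\sum_i\alpha_i\le1$ and $|G_i|\le1$. Assume that exchanging two sites $x_i,y_i$ reverses the sign of $G_i$ and changes $F$ by at most $\beta$. We claim that
\begin{equation}\label{moment}
\lambda(F^{16})\le C(D+\beta^8),\qquad\text{where }D=\sum_i\alpha_iD_{x_i,y_i}(\lambda).
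\end{equation}
Indeed, let $\Phi=F^{15}G_i$ and $\Phi'=\Phi^{x_i,y_i}$. Then
\[
|\Phi+\Phi'|\le15\beta(|F|+\beta)^{14},\qquad\Phi^2+\Phi'^2\le C(F^{16}+\beta^{16}).
\]
Write $2\lambda(\Phi)=\lambda(\Phi-\Phi')+\lambda(\Phi+\Phi')$, use \eqref{hellinger}, and sum with the weights $\alpha_i$. Adding the term $\lambda(F^{15}F_0)$, we find that $N=\lambda(F^{16})$ satisfies
\[
N\le C\sqrt{D(N+\beta^{16})}+C\beta N^{7/8}+C\beta^{15}.
\]
Young's inequality gives \eqref{moment}.

For \eqref{twoblock}, take $F=\sum_ug_\ell(u-x)[\eta(u+v)-\eta(u)]$. Each term is odd under the exchange of $u$ and $u+v$. For \eqref{oneblock}, write $\mathcal E(\eta,x)=\sum_{z:\,z_\perp=0}z_1p(z)F_z$, where
\[
F_z=\sum_{u,u'}g_\ell(u-x)g_\ell(u'-x)\,\eta(u)[\eta(u')-\eta(u+z)].
\]
The terms with $u'=u$ form $F_0$. Each other term is odd under the exchange of $u'$ and $u+z$, which are at distance at most $C\ell$. In both cases, we sum \eqref{moment} over $x\in B$ and apply \eqref{dirichlet}.
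\end{proof}

\begin{thebibliography}{99}
\bibitem{ACJL} F.J. Alexander, Z. Cheng, S.A. Janowsky, J.L. Lebowitz. Shock fluctuations in the two-dimensional asymmetric simple exclusion process. \emph{J. Stat. Phys.} 68 (1992), 761--785.
\bibitem{ABBS} G. Amir, C. Bahadoran, O. Busani, E. Saada. Invariant measures for multilane exclusion process. arXiv:2105.12974.
\bibitem{Bah} C. Bahadoran. Hydrodynamics and hydrostatics for a class of asymmetric particle systems with open boundaries. \emph{Comm. Math. Phys.} 310 (2012), 1--24.
\bibitem{BL} M. Bramson, T.M. Liggett. Exclusion processes in higher dimensions: stationary measures and convergence. \emph{Ann. Probab.} 33 (2005), 2255--2313.
\bibitem{BLM} M. Bramson, T.M. Liggett, T. Mountford. Characterization of stationary measures for one-dimensional exclusion processes. \emph{Ann. Probab.} 30 (2002), 1539--1575.
\bibitem{BM} M. Bramson, T. Mountford. Stationary blocking measures for one-dimensional nonzero mean exclusion processes. \emph{Ann. Probab.} 30 (2002), 1082--1130.
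\bibitem{DG} E. De Giorgi. Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari. \emph{Mem. Accad. Sci. Torino} 3 (1957), 25--43.
\bibitem{FLS} P.A. Ferrari, J.L. Lebowitz, E. Speer. Blocking measures for asymmetric exclusion processes via coupling. \emph{Bernoulli} 7 (2001), 935--950.
\bibitem{FT} J. Fritz, B. T\'oth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. \emph{Comm. Math. Phys.} 249 (2004), 1--27.
\bibitem{GP} F. Golse, B. Perthame. Optimal regularizing effect for scalar conservation laws. \emph{Rev. Mat. Iberoam.} 29 (2013), 1477--1504.
\bibitem{GPV} M.Z. Guo, G.C. Papanicolaou, S.R.S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118 (1988), 31--59.
\bibitem{Jung} P. Jung. Extremal reversible measures for the exclusion process. \emph{J. Stat. Phys.} 112 (2003), 165--191.
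\bibitem{KLS} S. Katz, J.L. Lebowitz, H. Spohn. Nonequilibrium steady states of stochastic lattice gas models of fast ionic conductors. \emph{J. Stat. Phys.} 34 (1984), 497--537.
\bibitem{KL} C. Kipnis, C. Landim. \emph{Scaling Limits of Interacting Particle Systems.} Springer, 1999.
\bibitem{L76} T.M. Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.} 4 (1976), 339--356.
\bibitem{L85} T.M. Liggett. \emph{Interacting Particle Systems.} Springer, 1985.
\bibitem{Mar} K. Marton. Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration. \emph{Ann. Probab.} 24 (1996), 857--866.
\bibitem{Rez} F. Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.} 140 (1991), 417--448.
\bibitem{Sil} L. Silvestre. Oscillation properties of scalar conservation laws. \emph{Comm. Pure Appl. Math.} 72 (2019), 1321--1348.
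\bibitem{Tar} L. Tartar. Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium, Vol. IV}, Pitman, 1979, 136--212.
\end{thebibliography}
\end{document}
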